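\documentclass[12pt]{amsart}

\usepackage{amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\diff}{Diff}
\DeclareMathOperator{\homeo}{Homeo}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbf{D}}
\newcommand{\HH}{\mathcal{H}}

\begin{document}

\title[Optimal regularity in the Liv\v{s}ic theorem]{The Optimal
  Regularity in the Liv\v{s}ic Theorem for Diffeomorphism Groups, and
  its Failure in Class $C^1$}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
  Consider H\"older cocycles over a transitive Anosov diffeomorphism
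  or flow which take values in the diffeomorphisms of a compact
  manifold $N$ and are trivial on periodic orbits. Over an Anosov
  diffeomorphism they are known to be coboundaries if their values are
  $C^{1+\beta}$.

  We find the exact regularity that is needed. Let $\dim N\ge2$ and
  let $\omega$ be a concave modulus of continuity. All such cocycles
  whose derivatives have modulus $\omega$ are coboundaries in
  $\homeo(N)$ if and only if
  $\int_1^\infty t^{-2}\log(1/\omega(e^{-t}))\,dt=\infty$. In
  particular the Liv\v{s}ic theorem is false in $\diff^1(N)$.

  For moduli that do not oscillate, the same condition decides whether
  the equation can be solved in $\diff^1(N)$, and it is also the
  threshold for matrix cocycles. For the circle, the threshold for
  solutions in $\diff^1$ is the Dini condition.
\end{abstract}

\maketitle

\section{Introduction}

The purpose of this paper is to determine how smooth the values of a
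diffeomorphism valued cocycle have to be for the Liv\v{s}ic theorem to
hold.

The definitions are in Section~\ref{sec:prelim}, but the question is
easily described. Let $f^t$ be a transitive Anosov diffeomorphism
($t\in\Z$) or flow ($t\in\R$) on $M$, and let $\Phi(x,t)$ be a cocycle
over $f^t$ with values in a group $G$. One looks for a continuous
$\phi:M\to G$ with
\begin{equation}\label{eq:cob}
  \Phi(x,t)=\phi(f^tx)\,\phi(x)^{-1}.
\end{equation}
This can only be possible if $\Phi(p,T)=\Id$ whenever $f^Tp=p$, in
which case one says that the \emph{periodic orbit obstruction}
vanishes. Liv\v{s}ic \cite{Liv71,Liv72} proved the converse for
H\"older cocycles in commutative groups, and for Lie group valued
cocycles that are localized near the identity. Kalinin \cite{Kal11}
removed the localization for matrices, and Grabarnik and Guysinsky
\cite{GG17} removed it for Banach rings.

The case $G=\diff^r(N)$ was first treated by Ni\c{t}ic\u{a} and
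T\"or\"ok \cite{NT95}. De la Llave and Windsor \cite[Section
5]{dlLW10} allowed any compact manifold $N$, and flows as well as
diffeomorphisms in the base. They assume a localization inequality and
find a solution in $\diff^{r-3}(N)$. They returned to the loss of
derivatives in \cite{dlLW11}. Kocsard and Potrie \cite{KP16} worked in
$\diff^1(N)$ without localization. They showed that for the circle the
periodic data force the Lyapunov exponents along the fibers to vanish,
and they conjectured that the Liv\v{s}ic theorem holds in every
dimension. Avila, Kocsard and Liu \cite{AKL18} proved it, in discrete
time, for $\diff^{1+\beta}(N)$ with $\beta>0$. (They also report
independent work of Guysinsky.) To our knowledge this is the best
result available; see \cite{Sad26} for a recent account. Their proof
uses Pesin theory, which is known to break down in class $C^1$
\cite{Pug84,BCS13}, and it leaves the $C^1$ case open.

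For real valued cocycles the role of regularity is understood:
Liv\v{s}ic observed that a Dini modulus of continuity suffices, and
this is sharp \cite{JZ26}; see also \cite{JZZ26}. For matrices, Bochi
\cite{Boc25} showed that the periodic approximation of Lyapunov
exponents used in \cite{Kal11} can fail for continuous cocycles, while
\cite{BLR26} recovers it in the presence of holonomies.

We keep the H\"older dependence on $x$, and assume that the derivative
of $\Phi(x,t)$ has a concave modulus of continuity $\omega$. The answer
is governed by the condition
\begin{equation}\tag{Q}\label{Q}
  \int_1^\infty\frac{\ell(t)}{t^2}\,dt=\infty,
  \qquad\text{where }\ \ell(t)=\log\frac1{\omega(e^{-t})},
\end{equation}
which has the form of the Denjoy--Carleman criterion for
quasi-analyticity. H\"older moduli satisfy it. The moduli given near $0$
by $s^{1/(\log\log(1/s))^\gamma}$, $\gamma>0$, are not H\"older, and
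they satisfy it exactly when $\gamma\le1$.

If \eqref{Q} holds and the periodic orbit obstruction vanishes, then
\eqref{eq:cob} has a H\"older solution in $\homeo(N)$, for
diffeomorphisms and for flows, with no localization
(Theorem~\ref{thm:main}). The solution is in $\diff^1(N)$ if also
\begin{equation}\tag{R}\label{R}
  \lim_{t\to\infty}\frac{\ell(t)}{\log t}=\infty .
\end{equation}
Condition \eqref{R} follows from \eqref{Q} whenever the limit exists in
$[0,\infty]$, so it only excludes oscillating moduli.

If \eqref{Q} fails and $\dim N\ge2$, then over every transitive Anosov
system there is a volume preserving cocycle, with Lipschitz generator
and trivial periodic data, for which \eqref{eq:cob} has no continuous
solution even in $\homeo(N)$ (Theorem~\ref{thm:counter}). So the
conjecture of \cite{KP16} is false in class $C^1$. We also prove that,
under \eqref{R}, condition \eqref{Q} is the exact threshold for
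matrices, and that for the circle the threshold for differentiable
solutions is the Dini condition. We do not decide for which of the
moduli that satisfy \eqref{Q} but not \eqref{R} the solutions are always
differentiable.

The positive result follows the plan of \cite{KP16,AKL18}. One shadows
an orbit with a positive exponent by an orbit over a periodic point,
using Lyapunov norms as in \cite{Kal11}, and reaches a contradiction.
The new ingredient is Lemma~\ref{lem:cross}, which replaces the usual
subexponential bound on these norms by a sharper bound along a sequence
of times. The counterexample is a limit of coboundaries, in the spirit
of \cite{AK70}. Its derivative is built from hyperbolic blocks and small
rotations, as in \cite{You97}, arranged here along the paperfolding
sequence. A commutator is used to make it Lipschitz in $x$.

\section{Preliminaries on Anosov Systems and Cocycles}
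\label{sec:prelim}

Throughout, $M$ and $N$ are compact connected Riemannian manifolds
without boundary, and $f^t$ is a $C^1$ topologically transitive Anosov
diffeomorphism or flow on $M$. The time $t$ ranges over $\Z$ or $\R$
accordingly. We write $d$ for the distance in either manifold. The
letter $C$ denotes constants that may change from line to line. The
standard facts about Anosov systems that we use are in
\cite{KH95,FH19}.

\subsection{Closing orbits}

Local product structure says that $W^u_\loc(x)$ meets
$W^{cs}_\loc(x')$ when $x$ and $x'$ are close. For diffeomorphisms,
$W^{cs}$ means $W^s$. Fix $\tau>0$ such that distances along $W^s$ and
$W^u$ contract at least as fast as $Ce^{-\tau|t|}$, in forward and
backward time respectively.

\begin{lemma}\label{lem:closing}
  There are $K\ge1$ and $0<\delta_0\le1/K$ such that for all $x\in M$
  and $T\ge0$:
  \begin{enumerate}
  \item[a)] If $\delta=d(x,f^Tx)<\delta_0$, there are $p$ and $T'$ with
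    $f^{T'}p=p$, $|T-T'|\le K\delta$ and
    \[
      d(f^tx,f^tp)\le K\delta\,e^{-\tau\min(t,T-t)},\qquad 0\le t\le T.
    \]
  \item[b)] In any case, there are $p$ and $T'\in[T,T+K]$ with
    $f^{T'}p=p$ and
    \[
      d(f^tx,f^tp)\le Ke^{-\tau\min(t,T-t)},\qquad 0\le t\le T.
    \]
  \end{enumerate}
\end{lemma}

\begin{proof}
  Part a) is the Anosov closing lemma. (For a flow and small $T$, take
  $p=x$ and $T'=0$.) For b), fix a small $\epsilon$. By transitivity
  and compactness there are $w$ and $s\ge1$, with $s$ bounded
  independently of $x$ and $T$, such that $d(w,f^Tx)<\epsilon$ and
  $d(f^sw,x)<\epsilon$. Let $x'$ be the point with
  $f^Tx'\in W^u_\loc(f^Tx)\cap W^{cs}_\loc(w)$. Then
  $d(f^tx',f^tx)\le C\epsilon e^{-\tau(T-t)}$ for $t\le T$, and
  $d(x',f^{T+s}x')\le C\epsilon$. Apply a) to $x'$ and $T+s$, and
  enlarge $K$.
\end{proof}

\subsection{Moduli of continuity}

A \emph{modulus} is a continuous, nondecreasing, concave function
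$\omega$ on $[0,\infty)$ with $\omega(0)=0$, normalized by
$\omega(1)=1$. Concavity gives
\begin{equation}\label{eq:concave}
  \omega(s)\min(1,u/s)\le\omega(u)\qquad(s,u>0).
\end{equation}
In particular $\omega(u)\ge u$ for $u\le1$, and
$\omega(Cu)\le C\omega(u)$ for $C\ge1$. The Dini condition is
\begin{equation}\tag{D}\label{D}
  \omega^*(s):=\int_0^s\frac{\omega(u)}u\,du<\infty .
\end{equation}
It follows from \eqref{R}. For any $c>0$ it is equivalent to
$\sum_i\omega(e^{-ci})<\infty$, and
\begin{equation}\label{eq:dini}
  \sum_{i\ge0}\omega(se^{-ci})\le(1+c^{-1})\,\omega^*(s).
\end{equation}
Since $\ell$ is monotone, \eqref{Q} is equivalent, for any $c>0$, to
the divergence of $\sum_n\ell(cn)/n^2$, and also to that of
$\sum_j\ell(c2^j)/2^j$. Finally, if $\lambda(n)\ge0$ is nondecreasing,
summation by parts shows that
\begin{equation}\label{eq:abel}
  \sum_n\frac{\lambda(n)}{n^2}=\infty\quad\Longrightarrow\quad
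  \sum_n\frac{\lambda(n)-\lambda(n-1)}n=\infty .
\end{equation}

\subsection{Cocycles}

A cocycle is a map with $\Phi(x,t+s)=\Phi(f^tx,s)\Phi(x,t)$. Its
\emph{generator} is $\eta_x=\Phi(x,1)$ in discrete time. In continuous
time it is the field of vector fields, or of matrices, $\eta_x$ such
that $\frac d{dt}\Phi(x,t)=\eta_{f^tx}\circ\Phi(x,t)$.

To compare derivatives at different points we write them as matrices.
Let $T^r_yN$ be the dual of the space of $r$-jets at $y$ of functions
vanishing at $y$, so that $T^1N=TN$. Realize $T^rN$ as a smooth
sub-bundle of a trivial Euclidean bundle, isometrically if $r=1$. For a
$C^r$ map $g$ of $N$, let $\D^rg(y)$ be the orthogonal projection on
$T^r_yN$ followed by the map $T^r_yN\to T^r_{g(y)}N$ induced by $g$.
This matrix records the derivatives of $g$ up to order $r$, and
$\D^r(g\circ h)(y)=\D^rg(h(y))\,\D^rh(y)$. The usual $C^0$ and $C^r$
distances are
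\begin{align*}
  d_0(g,h)&=\max_y d(g(y),h(y)),\\
  d_r(g,h)&=d_0(g,h)+\max_y\|\D^rg(y)-\D^rh(y)\|.
\end{align*}

\begin{defn}\label{def:class}
  Let $0<\alpha\le1$ and $r\ge1$. A cocycle with values in
  $\diff^r(N)$ is of \emph{class $(\alpha,\omega)$ and order $r$} if
  there is $A$ such that
  \begin{align*}
    d_0\bigl(\Phi(x,t),\Phi(x',t')\bigr)&\le A\delta^\alpha,\\
    \|\D^r\Phi(x,t)(y)-\D^r\Phi(x',t')(y')\|&\le
    A\,\omega\bigl(\delta^\alpha+d(y,y')\bigr)
  \end{align*}
  for all $x,x',y,y'$ and $|t|,|t'|\le1$, where
  $\delta=d(x,x')+|t-t'|$. If no order is mentioned, it is $1$.
\end{defn}

\begin{rem}\label{rem:generator}
  Order $r$ implies order $1$. The conditions hold if the generator is
  $\alpha$-H\"older in $x$ for the $C^r$ distance, and its derivatives
  of order $r$ have modulus $C\omega$ in $y$, uniformly in $x$. This
  follows from the formula for the derivatives of an inverse in
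  discrete time, and from Gronwall's inequality in continuous time.
\end{rem}

All our hypotheses are preserved when time is reversed. We will
therefore prove growth estimates only for positive times.

\section{Liv\v{s}ic Theory for Matrix Valued Cocycles}
\label{sec:matrix}

In this section $B(x,t)$ is a cocycle of square matrices. In view of
the application to $\D^r\Phi$, we allow $B(x,0)$ to be an orthogonal
projection rather than the identity. We say that $B$ is of class
$(\alpha,\omega)$, with constant $A\ge1$, if for $|t|,|t'|\le1$
\[
  \|B(x,t)\|\le A,\qquad
  \|B(x,t)-B(x',t')\|\le A\,\omega\bigl((d(x,x')+|t-t'|)^\alpha\bigr).
\]
The vanishing of the periodic orbit obstruction means that
$B(p,T')=B(p,0)$ if $f^{T'}p=p$. It implies
\begin{equation}\label{eq:short}
  B(p,t)=B(p,t-T')\qquad\text{for all }t.
\end{equation}

\begin{theorem}\label{thm:matrix}
  Let $B$ be a matrix cocycle of class $(\alpha,\omega)$ with constant
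  $A$. Suppose that:
  \begin{enumerate}
  \item The periodic orbit obstruction vanishes.
  \item Either $\omega$ satisfies \eqref{Q} and \eqref{R}, or $\omega$
    satisfies \eqref{D} and $B(x,0)$ has rank one.
  \end{enumerate}
  Then there is $C$, depending only on $f^t$, $\alpha$, $\omega$ and
  $A$, such that $\|B(x,t)\|\le C$ for all $x$ and $t$, and
  \begin{equation}\label{eq:return}
    \|B(x,T)-B(x,0)\|\le C\,\omega^*\bigl(d(x,f^Tx)^\alpha\bigr)
  \end{equation}
  whenever $T\ge0$ and $d(x,f^Tx)<\delta_0$. If $B(x,0)\equiv\Id$, then
  $B(x,t)=\phi(f^tx)\phi(x)^{-1}$ for a continuous function $\phi$ with
  invertible values.
\end{theorem}

The proof uses two lemmas, in which we assume (1). Put $G(0)=1$ and
\[
  G(n)=\sup_x\max\{1,\|B(x,n)\|,\|B(x,-n)\|\},\qquad n\ge1 .
\]

\begin{lemma}\label{lem:poly}
  If \eqref{Q} and \eqref{R} hold, then $G(n)\le C(1+n)^k$, where $C$
  and $k$ depend only on $f^t$, $\alpha$, $\omega$ and $A$.
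\end{lemma}

\begin{proof}
  Given $x$ and $n\ge1$, let $T=\lfloor n/4\rfloor$. Apply
  Lemma~\ref{lem:closing} b) to the orbit segment from $f^{-T}x$ to
  $f^{n+T}x$. We get a point $p$, with a period
  $T'\in[n+2T,n+2T+K]$, such that $d(f^ix,f^ip)\le Ke^{-\tau T}$ for
  $0\le i\le n$. By \eqref{eq:short}, $\|B(p,n)\|\le A^{K+1}G(2T)$.
  Now pass from $B(p,n)$ to $B(x,n)$ by changing one factor at a time.
  With $\lambda(n)=\ell(\alpha\tau\lfloor n/4\rfloor)$ this gives
  \begin{equation}\label{eq:rec}
    G(n)\le C_1G(2T)+C_1ne^{-\lambda(n)}\max_{0\le i<n}G(i)\,G(n-1-i).
  \end{equation}

  Choose $k$ with $(3/2)^k\ge2C_1$. By \eqref{R} there is $m_0\ge2$
  such that $C_1n(1+n)^ke^{-\lambda(n)/2}\le1/2$ for $n\ge m_0$. Let
  $a_m=(\lambda(m)-\lambda(m-1))/2$. By \eqref{Q} and \eqref{eq:abel}
  there is $m_1$ with $\sum_{m=m_0}^{m_1}a_m/m\ge\log A$. It is enough
  to prove that $\log G(n)\le h(n)$, where
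  \[
    h(n)=k\log(1+n)+\sum_{m=m_0}^{m_1}a_m\min(1,n/m).
  \]
  For $n\le m_0$ we have $h(n)\ge n\log A\ge\log G(n)$. Let $n>m_0$ and
  assume the claim for smaller values. Since $2T\le n/2$, we have
  $h(n)-h(2T)\ge k\log(3/2)$, so the first term in \eqref{eq:rec} is at
  most $e^{h(n)}/2$. The quantity
  \[
    \min(1,i/m)+\min(1,(n-1-i)/m)-\min(1,n/m)
  \]
  is at most $0$ if $m\ge n$, and at most $1$ if $m<n$. Hence
  \[
    h(i)+h(n-1-i)\le h(n)+k\log(1+n)+\lambda(n)/2 .
  \]
  By the choice of $m_0$, the second term in \eqref{eq:rec} is also at
  most $e^{h(n)}/2$.
\end{proof}

\begin{lemma}\label{lem:compare}
  Suppose that $f^{T'}p=p$, that $|T-T'|\le K$, and that
  $d(f^tx,f^tp)\le\delta e^{-\tau\min(t,T-t)}$ for $0\le t\le T$. Then
  \[
    \|B(x,T)-B(p,T)\|\le C\sum_{i\ge0}G(i)^2G(2i)\,
    \omega(\delta^\alpha e^{-\alpha\tau i}).
  \]
\end{lemma}

\begin{proof}
  Let $m=\lfloor T/2\rfloor$, $Z_0=B(p,T)$ and
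  \[
    Z_i=B(f^{T-i}x,i)\,B(f^ip,T-2i)\,B(x,i),\qquad 1\le i\le m .
  \]
  To obtain $Z_{i+1}$ from $Z_i$ one replaces $p$ by $x$ in the two
  factors $B(f^ip,1)$ and $B(f^{T-i-1}p,1)$. Each of them changes by at
  most $A\omega(\delta^\alpha e^{-\alpha\tau i})$. The factor between
  them is $B(f^{i+1}p,T-2i-2)$, whose norm is at most $CG(2i)$ by
  \eqref{eq:short}. The two outer factors have norm at most $G(i)$.
  This bounds $\|Z_{i+1}-Z_i\|$ by the $i$-th term of the series.
  Finally, $B(x,T)$ is obtained from $Z_m$ by replacing $p$ by $x$ in
  the middle factor, whose duration is less than $2$. This change is
  bounded by the $m$-th term.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:matrix}]
  Given $x$ and $T\ge0$, take $p$ from Lemma~\ref{lem:closing} b). By
  \eqref{eq:short}, $B(p,T)$ is uniformly bounded. In the first case of
  (2), the series in Lemma~\ref{lem:compare} converges by
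  Lemma~\ref{lem:poly} and \eqref{R}. So $B(x,T)$ is uniformly bounded.
  In the second case, $\log\|B\|$ is an additive cocycle of class
  $(\alpha,\omega)$. Its values at $(x,T)$ and $(p,T)$ differ by at
  most $C\sum_i\omega(e^{-\alpha\tau i})$, and we reach the same
  conclusion.

  Now let $\delta=d(x,f^Tx)<\delta_0$, and take $p$ from
  Lemma~\ref{lem:closing} a). As $G$ is bounded,
  Lemma~\ref{lem:compare} and \eqref{eq:dini} give
  $\|B(x,T)-B(p,T)\|\le C\omega^*(\delta^\alpha)$. The matrix
  $B(p,T)=B(p,T-T')$ is within $C\omega(\delta^\alpha)$ of $B(x,0)$.
  This proves \eqref{eq:return}.

  For the last statement let $x^*$ have a dense orbit, and put
  $\phi(f^tx^*)=B(x^*,t)$. Both $\phi$ and $\phi^{-1}$ are bounded, and
  $\phi$ is uniformly continuous by \eqref{eq:return}. Its extension to
  $M$ is the solution.
\end{proof}

\section{Deriving Localization from the Periodic Data}
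\label{sec:local}

For a cocycle $\Phi$ with values in $\diff^1(N)$, let $\Gamma(n)$ be
the supremum over $x$ of the Lipschitz constants of $\Phi(x,n)$ and
$\Phi(x,-n)$. A localization hypothesis requires that $\Gamma$ grows
more slowly than a given exponential. We show that under \eqref{Q} this
is a consequence of the periodic orbit obstruction.

\subsection{A lemma on level crossings}

\begin{lemma}\label{lem:cross}
  Let $F$ preserve a probability measure $\mu$, and let $u$ be a
  measurable real function with $u\circ F\le u+C$. Let
  $\lambda(n)\ge0$ be nondecreasing, with
  $\sum_n\lambda(n)/n^2=\infty$. Then for infinitely many $n$
  \[
    \mu\Bigl\{\max_{0\le i\le n}u\circ F^i\le\lambda(n)\Bigr\}\ge\frac12 .
  \]
\end{lemma}

\begin{proof}
  Let $q(s)=\mu\{u\le s<u\circ F\}$. By Fubini's theorem,
  \[
    \int_\R q(s)\,ds=\int(u\circ F-u)^+\,d\mu\le C.
  \]
  An orbit on which $u$ exceeds $s$ either starts above $s$ or crosses
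  this level. Hence
  \[
    \mu\Bigl\{\max_{0\le i\le n}u\circ F^i>s\Bigr\}\le\mu\{u>s\}+n\,q(s).
  \]
  Suppose that the conclusion fails for all large $n$. Since
  $\lambda(n)\to\infty$, for large $n$ and
  $\lambda(n-1)<s\le\lambda(n)$ we get $1/2\le1/4+nq(s)$. So
  $q\ge1/(4n)$ on this interval. By \eqref{eq:abel}, $q$ is not
  integrable, which is a contradiction.
\end{proof}

\subsection{Subexponential growth of the derivative}

\begin{prop}\label{prop:growth}
  Let $\Phi$ be a $\diff^1(N)$ valued cocycle of class
  $(\alpha,\omega)$ whose periodic orbit obstruction vanishes. If
  $\omega$ satisfies \eqref{Q}, or if $\dim N=1$, then
  $\frac1n\log\Gamma(n)\to0$.
\end{prop}

\begin{proof}
  We assume \eqref{Q}, and indicate the changes for $\dim N=1$ at the
  end. Let $\Lambda\ge2$ bound $\|D\Phi(x,t)\|$ for $|t|\le1$. For
  $z=(x,y)$ put $F(z)=(f^1x,\Phi(x,1)y)$ and $L(z)=D\Phi(x,1)(y)$. Then
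  $L$ generates a continuous linear cocycle $L^m$ over the
  homeomorphism $F$ of $M\times N$. The exponential growth rate of
  $\sup_z\|L^m(z)\|$ is the supremum of the top Lyapunov exponents of
  the ergodic measures \cite{Sch98}. If the proposition is false we may
  therefore assume that some ergodic $\mu$ has a positive exponent.

  Choose $\chi>0$ smaller than all the positive exponents of $\mu$.
  Then choose $\theta>0$ and $\epsilon>0$ with
  \begin{equation}\label{eq:choice}
    \theta\,(2\log\Lambda+\alpha\tau/4)<\chi/2,\qquad
    \epsilon<\min(\chi/3,\,\alpha\tau\theta/8).
  \end{equation}

  \emph{Lyapunov norms.} For almost every $z$ write
  $T_yN=E^u\oplus E^c$, where $E^u$ is the sum of the Oseledets spaces
  with positive exponent and $E^c$ is the sum of the others. Put
  $|v|_z=\max(|v^u|_z,|v^c|_z)$, where
  \[
    |v^u|_z=\sum_{m\ge0}e^{\chi m}\|L^{-m}v^u\|,\qquad
    |v^c|_z=\sum_{m\ge0}e^{-\epsilon m}\|L^mv^c\| .
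  \]
  Then $\|v\|\le2|v|_z$, and
  \begin{equation}\label{eq:lyap}
    e^\chi|v^u|_z\le|Lv^u|_{Fz}\le(\Lambda+e^\chi)|v^u|_z,\qquad
    |Lv^c|_{Fz}\le e^\epsilon|v^c|_z .
  \end{equation}
  Let $\Theta(z)=\max_{v\ne0}|v|_z/\|v\|$. By \eqref{eq:lyap} and
  $\|v\|\le\Lambda\|Lv\|$, we have $\Theta\circ F\le C\Theta$.

  Write $\rho=\rho(n)=e^{-\alpha\tau\theta n/2}$. We apply
  Lemma~\ref{lem:cross} to $u=\log\Theta$ and
  $\lambda(n)=\frac12\ell(\alpha\tau\theta n/2)$. For arbitrarily large
  $n$ it provides a point $z=(x,y)$ with
  \begin{equation}\label{eq:Theta}
    \Theta(F^iz)\le\omega(\rho)^{-1/2}\le\rho^{-1/2},\qquad 0\le i\le n.
  \end{equation}
  Write $F^iz=(f^ix,y_i)$, $L_i=L(F^iz)$ and
  $|\cdot|_i=|\cdot|_{F^iz}$. The constants below do not depend on $n$.

  \emph{The periodic orbit.} Let $T=\lceil\theta n\rceil$. As in
  Lemma~\ref{lem:poly}, there is $p$, with a period
  $T'\in[n+2T,n+2T+K]$, such that $d(f^ix,f^ip)\le Ke^{-\tau T}$ for
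  $0\le i\le n$. Since $\Phi(p,n)=\Phi(p,n-T')$,
  \begin{equation}\label{eq:upper}
    \|D\Phi(p,n)\|\le C\Lambda^{2\theta n}\quad\text{on all of }N.
  \end{equation}
  For $v\in T_{y_i}N$ with $\|v\|\le\rho$, let
  \[
    g_i(v)=\exp_{y_{i+1}}^{-1}\bigl(\Phi(f^ip,1)(\exp_{y_i}v)\bigr).
  \]
  Definition~\ref{def:class} gives $\|g_i(0)\|\le C\rho^2$ and
  $\|Dg_i(v)-L_i\|\le C\omega(\rho)$. By \eqref{eq:Theta},
  \begin{equation}\label{eq:small}
    |g_i(0)|_{i+1}\le C\rho^{3/2},\qquad
    |(Dg_i(v)-L_i)w|_{i+1}\le\kappa\,|w|_i,
  \end{equation}
  where $\kappa=C\omega(\rho)^{1/2}$ tends to $0$ as $n\to\infty$.

  \emph{Shadowing in the fiber.} We look for $v_0,\dots,v_n$ with
  $\|v_i\|\le\rho$ and $v_{i+1}=g_i(v_i)$. Consider the set
  $\mathcal B$ of sequences with $|v_i|_i\le\rho'e^{2\epsilon i}$, where
  $\rho'=\rho e^{-2\epsilon n}/2$. They satisfy $\|v_i\|\le\rho$. Given
  $v\in\mathcal B$, put $h_k=g_k(v_k)-L_kv_k$ and
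  \[
    \tilde v_i=\sum_{k=0}^{i-1}L_{i-1}\cdots L_{k+1}\,h_k^c
    -\sum_{k=i}^{n-1}(L_k\cdots L_i)^{-1}h_k^u .
  \]
  Then $\tilde v_{i+1}=L_i\tilde v_i+h_i$. By \eqref{eq:small},
  $|h_k|_{k+1}\le(C\rho^{3/2}+\kappa\rho')e^{2\epsilon(k+1)}$. Summing
  two geometric series, with the help of \eqref{eq:lyap} and
  $3\epsilon<\chi$, we get
  \[
    |\tilde v_i|_i\le
    \frac{C\rho^{3/2}+\kappa\rho'}{1-e^{-\epsilon}}\,e^{2\epsilon i}.
  \]
  By \eqref{eq:choice}, $\rho^{3/2}/\rho'\to0$. So for large $n$ the map
  $v\mapsto\tilde v$ sends the compact convex set $\mathcal B$ to
  itself. It has a fixed point by Brouwer's theorem, and a fixed point
  satisfies $v_{i+1}=g_i(v_i)$.

  \emph{The contradiction.} For large $n$ we have
  $e^\epsilon+\kappa\le e^{\chi/2}\le e^\chi-\kappa$. By
  \eqref{eq:lyap} and \eqref{eq:small}, the maps $Dg_i(v_i)$ then
  preserve the cones $|w^c|\le|w^u|$, and expand the vectors in them by
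  at least $e^{\chi/2}$. Using \eqref{eq:Theta} to return to the
  Riemannian norm, we obtain
  \[
    \|D\Phi(p,n)(\exp_{y_0}v_0)\|\ge C^{-1}\rho^{1/2}e^{\chi n/2}
    =C^{-1}e^{(\chi/2-\alpha\tau\theta/4)n}.
  \]
  By \eqref{eq:choice}, this contradicts \eqref{eq:upper} for large $n$.

  If $\dim N=1$, then $|\cdot|_z=\Theta(z)\|\cdot\|$. Since
  $\Theta\circ F\le C\Theta$, the second estimate in \eqref{eq:small}
  holds with $\kappa=C\omega(\rho)$, whatever the size of $\Theta$. The
  rest of the proof only uses $\Theta(F^iz)\le\rho^{-1/2}$, which
  follows from Lemma~\ref{lem:cross} with
  $\lambda(n)=\alpha\tau\theta n/4$.
\end{proof}

\section{Liv\v{s}ic Theory for Diffeomorphisms of Low Regularity}
\label{sec:main}

\begin{theorem}\label{thm:main}
  Let $f^t$ be a $C^1$ topologically transitive Anosov diffeomorphism
  or flow on $M$. Let $\Phi$ be a $\diff^r(N)$ valued cocycle of class
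  $(\alpha,\omega)$ and order $r\ge1$. Suppose that:
  \begin{enumerate}
  \item The periodic orbit obstruction vanishes.
  \item The modulus $\omega$ satisfies \eqref{Q}, or $\dim N=1$.
  \end{enumerate}
  Then \eqref{eq:cob} has a solution $\phi:M\to\homeo(N)$ with
  \begin{equation}\label{eq:holder}
    d_0(\phi(x),\phi(x'))\le C\,d(x,x')^\alpha .
  \end{equation}
  Suppose moreover that $\omega$ satisfies \eqref{Q} and \eqref{R}, or
  that $\dim N=r=1$ and $\omega$ satisfies \eqref{D}. Then $\phi$ takes
  values in $\diff^r(N)$ and
  \begin{equation}\label{eq:smooth}
    d_r(\phi(x),\phi(x'))\le C\,\omega^*\bigl(d(x,x')^\alpha\bigr).
  \end{equation}
\end{theorem}

\begin{rem}
  In the main theorem of \cite{dlLW10} the generator is an
  $\alpha$-H\"older family of $C^r$ vector fields. If $r\ge2$, the
  cocycle is then of order $r-1$ with $\omega(s)=s$. So
  Theorem~\ref{thm:main} gives a solution in $\diff^{r-1}(N)$,
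  $\alpha$-H\"older for $d_{r-1}$, with no localization. We do not study
  the modulus of continuity in $y$ of the top derivative of $\phi(x)$.
  For H\"older moduli and discrete time, see \cite{dlLW11,AKL18}.
\end{rem}

\begin{proof}
  Let $x^*$ have a dense orbit, and put $\phi(f^tx^*)=\Phi(x^*,t)$.

  Suppose that $T\ge0$ and $\delta=d(x,f^Tx)<\delta_0$, and take $p$
  from Lemma~\ref{lem:closing} a). We repeat the proof of
  Lemma~\ref{lem:compare} with $\Phi$ in place of $B$ and $d_0$ in place
  of the norm. Composition on the right with a diffeomorphism preserves
  $d_0$, and composition on the left multiplies it by at most the
  Lipschitz constant. The result is
  \[
    d_0\bigl(\Phi(x,T),\Phi(p,T)\bigr)\le
    C\sum_{i\ge0}\Gamma(i)\Gamma(2i)\,\delta^\alpha e^{-\alpha\tau i}
    \le C\delta^\alpha,
  \]
  where the series converges by Proposition~\ref{prop:growth}. Also
  $\Phi(p,T)=\Phi(p,T-T')$ is within $C\delta^\alpha$ of the identity.
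  Hence, for $x$ in the orbit of $x^*$,
  \[
    d_0\bigl(\phi(f^Tx),\phi(x)\bigr)=d_0\bigl(\Phi(x,T),\Id\bigr)
    \le C\delta^\alpha .
  \]
  So $\phi$ extends to a map from $M$ to $C^0(N,N)$, which satisfies
  \eqref{eq:holder} and $\phi(f^tx)=\Phi(x,t)\circ\phi(x)$.

  Each $\phi(x)$ is onto, being a uniform limit of surjections. To see
  that it is one-to-one, fix $y,y'$ and consider the invariant set
  $Z=\{x:\phi(x)y=\phi(x)y'\}$. If $x\in Z$ and $x'\in W^s(x)$, then by
  \eqref{eq:holder}
  \[
    d(\phi(x')y,\phi(x')y')\le
    \Gamma(n)\,d(\phi(f^nx')y,\phi(f^nx')y')
    \le C\,\Gamma(n)e^{-\alpha\tau n}\to0 .
  \]
  So $Z$ is a union of stable leaves, and likewise of unstable leaves.
  By local product structure it is open. If it is not empty it meets
  the orbit of $x^*$, where $\phi$ is invertible, and so $y=y'$. This
  proves the first statement.

  For the second statement, fix $y\in N$ and let
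  \[
    B_y(x,t)=\D^r\Phi(x,t)\bigl(\phi(x)y\bigr).
  \]
  This is a matrix cocycle over $f^t$ whose periodic orbit obstruction
  vanishes. By \eqref{eq:holder} it is of class $(\alpha,\omega)$, with
  a constant independent of $y$. So Theorem~\ref{thm:matrix} applies,
  uniformly in $y$. At $x=f^tx^*$ the matrix $\D^r\phi(x)(y)=B_y(x^*,t)$
  is bounded, and
  \[
    \D^r\phi(f^Tx)(y)-\D^r\phi(x)(y)=
    \bigl(B_y(x,T)-B_y(x,0)\bigr)\,\D^r\phi(x)(y).
  \]
  Thus \eqref{eq:return} gives \eqref{eq:smooth} on the dense orbit.
  Since $d_r$ is complete on $C^r(N,N)$, every $\phi(x)$ is $C^r$ and
  \eqref{eq:smooth} holds on $M$. The inverse of $\D^r\phi(f^tx^*)(y)$
  between the fibers is $B_y(f^tx^*,-t)$, which is also bounded. Hence
  every $\phi(x)$ has invertible derivative, and is a diffeomorphism.
\end{proof}

\section{Existence of Cocycles that are not Coboundaries}
\label{sec:counter}

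We now show that the conditions on $\omega$ cannot be weakened. We say
that a cocycle has a \emph{Lipschitz generator} if $\eta_x$ and
$\eta_x^{-1}$ are Lipschitz in $x$ for $d_1$ (discrete time), or if the
vector field $\eta_x$ is Lipschitz in $x$ for the $C^1$ norm
(continuous time). In both theorems $f^t$ is an arbitrary transitive
Anosov diffeomorphism or flow.

\begin{theorem}\label{thm:counter}
  Suppose that $\dim N\ge2$ and that $\omega$ does not satisfy
  \eqref{Q}. There is a volume preserving cocycle $\Phi$ of class
  $(1,\omega)$, with Lipschitz generator, such that:
  \begin{enumerate}
  \item The periodic orbit obstruction vanishes.
  \item For some $x_0\in M$ and $y\ne y'$ in $N$,
    \[
      \lim_{t\to+\infty}d\bigl(\Phi(x_0,t)y,\Phi(x_0,t)y'\bigr)=0 .
    \]
  \end{enumerate}
  In particular \eqref{eq:cob} has no continuous solution
  $M\to\homeo(N)$. There is also an unbounded $SL(2,\R)$ valued cocycle
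  of class $(1,\omega)$ that satisfies {\rm(1)}.
\end{theorem}

\begin{theorem}\label{thm:dini}
  Suppose that $\dim N\ge1$ and that $\omega$ does not satisfy
  \eqref{D}. There is a cocycle $\Phi$ of class $(1,\omega)$, with
  Lipschitz generator, whose periodic orbit obstruction vanishes and
  whose derivative is unbounded. In particular \eqref{eq:cob} has no
  continuous solution $M\to\diff^1(N)$.
\end{theorem}

Together with Theorems~\ref{thm:matrix} and \ref{thm:main}, these give
the following.

\begin{cor}
  Fix $f^t$, $N$, $\alpha$ and $\omega$. Consider all the cocycles of
  class $(\alpha,\omega)$ whose periodic orbit obstruction vanishes.
  \begin{enumerate}
  \item If $\dim N\ge2$, they are all coboundaries in $\homeo(N)$ if and
    only if \eqref{Q} holds.
  \item If $\dim N\ge2$ and \eqref{R} holds, they are all coboundaries
    in $\diff^1(N)$ if and only if \eqref{Q} holds. The same is true
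    for $GL(d,\R)$ valued cocycles, $d\ge2$.
  \item If $\dim N=1$, they are all coboundaries in $\homeo(N)$. They
    are all coboundaries in $\diff^1(N)$ if and only if \eqref{D} holds.
  \end{enumerate}
\end{cor}

\begin{rem}
  In discrete time, the first assertion of (3) is due to Kocsard and
  Potrie. Their Theorem~A \cite{KP16} also states that the solution is
  in $\diff^1$ for every H\"older cocycle in $\diff^1(\R/\Z)$. If
  H\"older continuity refers to the $C^1$ distance,
  Theorem~\ref{thm:dini} shows that this needs a further hypothesis. The
  reason is that the derivative along an invariant section, our $B_y$,
  need not be H\"older when the fiber maps are only $C^1$. The
  difficulty does not arise in class $C^{1+\beta}$, where \cite{KP16} is
  used in \cite{AKL18}.
\end{rem}

\subsection{A horseshoe}

Let $\Sigma=M$ in discrete time. In continuous time let $\Sigma$ be a
suitable small disc transverse to the flow. We give $\Sigma$ its
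Riemannian distance. There are a compact set $\HH$, an open neighborhood
$U$ of $\HH$ in $\Sigma$, and a $C^1$ embedding $g:U\to\Sigma$ of the
form $g(x)=f^{T(x)}x$, with $T(x)$ bounded, such that:
\begin{itemize}
\item $g(\HH)=\HH$, and $g|_\HH$ is conjugate to the full shift on two
  symbols.
\item $f^tx\notin U$ for $x\in U$ and $0<t<T(x)$.
\item $T(x)\ge10t_0$. Here $t_0=1$ in discrete time, and in continuous
  time $t_0>0$ is such that $U\times[0,10t_0]$ is a flow box.
\end{itemize}
This is a form of the Birkhoff--Smale theorem \cite{KH95,FH19}. The
orbits that stay near a periodic orbit and one of its transverse
homoclinic orbits are coded by arbitrary concatenations of two loops: a
turn $0$ around the periodic orbit, and an excursion $e$. Take for $\HH$
the points at the start of an excursion whose code is a concatenation of
$e0^{10}$ and $e0^{11}$, and take $U$ small.

Fix $\rho_*>0$ such that the closed $2\rho_*$-neighborhood of $\HH$ is a
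compact subset of $U\cap g(U)$. Let $L\ge2$ be a Lipschitz constant for
$g$ and $g^{-1}$ on it. There is $c>0$ such that two points of $\HH$
whose itineraries differ at the place $n\ge0$ are at least $cL^{-n}$
apart.

\subsection{A family of commutators}
\label{sec:comm}

Identify a ball in $N$ with $B(0,2)\subset\R^d$, so that the volume is a
multiple of Lebesgue measure. Let $V$ be a smooth vector field with
compact support in this ball, equal to the first coordinate vector $e_1$
on $B(0,1)$. Suppose that we are given:
\begin{itemize}
\item radii $r_j>0$, with $r_0\le1/10$ and $r_{j+1}\le r_j/4$;
\item smooth vector fields $Z_j$, taken from a finite set, with compact
  support in $B(0,2)$, and equal to linear maps $y\mapsto H_jy$ on
  $B(0,1)$.
\end{itemize}
Put $c_j=4r_j$, $\epsilon_0=1$, $\epsilon_j=\omega(r_j)$ for $j\ge1$,
and
\[
  Y(y)=\sum_{j\ge0}\epsilon_jr_j\,Z_j\Bigl(\frac{y-c_je_1}{r_j}\Bigr).
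\]
The terms are supported in the disjoint balls $B(c_je_1,2r_j)$, which
lie in the half space $y_1>0$. The derivative of the $j$-th term is
bounded by $C\epsilon_j$ and has Lipschitz constant $C\epsilon_j/r_j$.
So the series converges in $C^1$, and $DY$ has modulus $C\omega$ by
\eqref{eq:concave}.

Let $S^u$ and $R^u$ be the flows of $V$ and $Y$. On the $j$-th ball,
$R^u$ is conjugate by a similarity to the time $u\epsilon_j$ map of
$Z_j$. It follows that, for $|u|\le1$, $DR^u$ has modulus $C\omega$ and
$u\mapsto R^u$ is Lipschitz for $d_1$. Define
\[
  P(s)=S^s\circ R^{-1}\circ S^{-2s}\circ R^1\circ S^s .
\]
Then $P(0)=\Id$ and $P(-s)=P(s)^{-1}$. Moreover, with
$\vartheta=\exp(-\max_j\|H_j\|)$,
\begin{equation}\label{eq:linear}
  P(\pm c_j)\,y=\exp(\pm\epsilon_jH_j)\,y
  \qquad\text{for }\|y\|\le\vartheta r_j .
\end{equation}
Indeed, in $P(c_j)$ the first map carries $y$ into $B(c_je_1,r_j)$,
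where $R^1$ acts linearly about the center. The third map carries the
result to the half space $y_1<0$, where $R^{-1}$ is the identity, and
the last one brings it back. In $P(-c_j)$ the roles of $R^1$ and
$R^{-1}$ are exchanged.

The parameter $s$ enters $P(s)$ only through the smooth flow $S$. This
is the reason for the next lemma.

\begin{lemma}\label{lem:realize}
  Let $s,s'$ be Lipschitz functions with compact support in $U$. There
  is a cocycle $\Phi$ of class $(1,\omega)$, with Lipschitz generator,
  such that $\Phi(x,t)=P(s'(x))\circ P(s(x))$ whenever $x\in U$,
  $t\ge10t_0$ and $f^ux\notin U$ for $0<u<t$. It is the identity along
  the orbits that miss $U$. It preserves volume if $V$ and the $Z_j$ are
  divergence free.
\end{lemma}

\begin{proof}
  Let $\zeta:U\to[0,1]$ be Lipschitz, with compact support, and equal to
  $1$ on the supports of $s$ and $s'$. For $x\in U$ let
  $\xi_0(x),\dots,\xi_9(x)$ be the vector fields
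  \[
    sV,\ \zeta Y,\ -2sV,\ -\zeta Y,\ sV,\quad
    s'V,\ \zeta Y,\ -2s'V,\ -\zeta Y,\ s'V,
  \]
  with the coefficients evaluated at $x$. In discrete time let the
  generator at $f^ix$ be the time one map of $\xi_i(x)$. In continuous
  time let the generator at $f^{(i+u)t_0}x$, $0\le u\le1$, be
  $t_0^{-1}w(u)\xi_i(x)$, where $w(u)=6u(1-u)$. Let the generator be
  trivial at all other points. The regularity follows from the
  properties of $Y$ and $R^u$, and Remark~\ref{rem:generator}. The
  formula holds by construction if $\zeta(x)=1$. Otherwise
  $s(x)=s'(x)=0$, and both sides are the identity.
\end{proof}

\subsection{Folded towers}

\begin{lemma}\label{lem:towers}
  There are $\kappa>0$, a point $x_0\in\HH$, and functions
  $\sigma_j:\Sigma\to[-1,1]$, $j\ge0$, vanishing outside a fixed compact
  subset of $U$, with the following properties.
  \begin{enumerate}
  \item[a)] At each point at most one $\sigma_j$ is not zero. The
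    Lipschitz constant of $\sigma_j$ is at most $\rho_j^{-2}$, where
    $\rho_j=\exp(-\kappa2^{j+2})\le1/10$.
  \item[b)] All the $\sigma_j$ vanish at $x_0$, and
    $\sigma_j(g^tx_0)=(-1)^k$ if $t=2^j(2k+1)>0$.
  \item[c)] Let $P_j$ be maps from $[-1,1]$ to a group, with
    $P_j(0)=\Id$ and $P_j(-u)=P_j(u)^{-1}$. Put
    $\Pi(x)=P_j(\sigma_j(x))$ if $\sigma_j(x)\ne0$, and $\Pi(x)=\Id$ if
    all the $\sigma_j(x)$ vanish. Then the ordered product of $\Pi$ over
    the visits to $U$ of any periodic orbit is the identity.
  \end{enumerate}
\end{lemma}

\begin{proof}
  Let $\nu(n)$ be the exponent of $2$ in $n$. Let $x_0$ be the point
  whose itinerary is $\nu(n)\bmod2$ at the places $n\ne0$, and $0$ at
  the place $0$. Put $n_j=2^{j+2}$, and let $X_j$ be the closure of
  $\{g^{kn_j}x_0:k\in\Z\}$. Then $X_{j+1}\subset X_j$ and
  $g^{n_j}X_j=X_j$.

  Suppose that $l\not\equiv l'\pmod{n_j}$, and let $v=\nu(l'-l)$. Choose
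  $0\le n<2^{v+2}$ with $n+l\equiv2^{v+1}\pmod{2^{v+2}}$. Then
  $\nu(n+l)=v+1$ and $\nu(n+l')=v$. So the itineraries of $g^lx_0$ and
  $g^{l'}x_0$ differ at the place $n<2n_j$. Therefore the sets $g^tX_j$,
  $0\le t<n_j$, are at least $cL^{-2n_j}$ apart.

  Choose $\kappa$ so large that, for all $j$,
  \begin{equation}\label{eq:kappa}
    L^{n_j}\rho_j<\min\bigl(\rho_*,\ 1/10,\ cL^{-2n_j}/2\bigr).
  \end{equation}
  Let $U_j$ be the open $\rho_j$-neighborhood of $X_j$ in $\Sigma$. The
  sets $g^tU_j$, $0\le t<n_j$, are well defined and pairwise disjoint,
  and they lie within $\rho_*$ of $\HH$. For $x\in U_j$ we call
  $x,gx,\dots,g^{n_j-1}x$ a \emph{$j$-run}. It consists of consecutive
  visits to $U$, and different $j$-runs are disjoint.

  Let $\beta_j:\Sigma\to[0,1]$ have Lipschitz constant $2/\rho_j$, be
  $1$ within $\rho_j/2$ of $X_j$, and vanish outside $U_j$. Define
  \[
    \sigma_j(g^{2^j}x)=\beta_j(x),\qquad
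    \sigma_j(g^{3\cdot2^j}x)=-\beta_j(x)\qquad(x\in U_j),
  \]
  and $\sigma_j=0$ elsewhere. Its Lipschitz constant is at most
  $4L^{n_j}/\rho_j\le\rho_j^{-2}$.

  Since $\rho_{j+1}=\rho_j^2$, \eqref{eq:kappa} shows that
  $\beta_j(x)=\beta_j(g^{n_j}x)=1$ for $x\in U_{j+1}$. By induction, if
  $i<j$, a $j$-run splits into $i$-runs at whose first points
  $\beta_i=1$. Thus for $x\in U_j$, $i<j$ and $0\le t<n_j$,
  \begin{equation}\label{eq:run}
    \sigma_i(g^tx)=
    \begin{cases}
      (-1)^k&\text{if }t=2^i(2k+1),\\ 0&\text{otherwise.}
    \end{cases}
  \end{equation}
  In particular $\sigma_i$ vanishes at $t=2^j$ and $t=3\cdot2^j$, which
  completes the proof of a). Since $x_0\in U_j$ for all $j$, we also get
  b).

  To prove c), put $p(t)=P_i((-1)^k)$ for $t=2^i(2k+1)$, and
  \[
    W(t)=p(t)\cdots p(1),\qquad W_j=W(2^j-1),
  \]
  with $W(0)=\Id$. We have $p(-t)=p(t)^{-1}$. If $2^j$ does not divide
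  $t$, we also have $p(t+2^{j+1})=p(t)$. So the ordered products of $p$
  over the open intervals between $0$, $2^j$, $2\cdot2^j$, $3\cdot2^j$
  and $4\cdot2^j$ are $W_j$, $W_j^{-1}$, $W_j$ and $W_j^{-1}$. In
  particular
  \begin{equation}\label{eq:fold}
    W_{j+1}=W_j^{-1}\,P_j(1)\,W_j .
  \end{equation}
  Define $\Pi_j$ like $\Pi$, using only $\sigma_0,\dots,\sigma_j$, and
  let $\Pi_{-1}=\Id$. By \eqref{eq:run}, the product of $\Pi_j$ over the
  $j$-run starting at $x$ is
  \[
    W_j^{-1}P_j(-u)W_j\cdot W_j^{-1}P_j(u)W_j=\Id,\qquad u=\beta_j(x).
  \]
  The product of $\Pi_{j-1}$ is the same expression with $u=0$. Outside
  the $j$-runs, $\Pi_j=\Pi_{j-1}$.

  Now consider a periodic orbit. Changing the starting point conjugates
  the product, so we may start at a point which does not cut a $j$-run.
  Then the products of $\Pi_j$ and $\Pi_{j-1}$ are equal, and by
  induction both are the identity. Finally, $\Pi=\Pi_j$ on the orbit for
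  large $j$, since an $i$-run has $n_i$ distinct points.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:counter}}

Take $r_j=\rho_j^3=\exp(-12\kappa2^j)$. Since \eqref{Q} fails,
\[
  b:=\sum_{j\ge1}\frac{\log(2/\epsilon_j)}{2^{j+1}}
  =\sum_{j\ge1}\frac{\log2+\ell(12\kappa2^j)}{2^{j+1}}<\infty .
\]
Put $a=4b+12\kappa$. In the first two coordinates let
\[
  H_0=\begin{pmatrix}2a&0\\0&-2a\end{pmatrix},\qquad
  H_j=J=\begin{pmatrix}0&-1\\1&0\end{pmatrix}\quad(j\ge1),
\]
and let $H_j$ be zero in the other coordinates. We take $V$ and the
$Z_j$ of the form $(-\partial_2h,\partial_1h,0,\dots,0)$, where $h$ is a
cut-off of a linear or quadratic function. They are then divergence
free.

\subsubsection{The linear cocycle}

Use Lemma~\ref{lem:towers} with $P_j(u)=\exp(u\epsilon_jH_j)$ in
$SL(2,\R)$, and keep the notation $p(t)$, $W(t)$, $W_j$ of its proof.
For $W\in SL(2,\R)$ one has $W^{-1}JW=JW^{\top}W$. So \eqref{eq:fold}
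becomes
\[
  W_{j+1}=\cos\epsilon_j\,\Id+\sin\epsilon_j\,JW_j^\top W_j,
  \qquad j\ge1 .
\]
On a top eigenvector of $W_j^\top W_j$ the two terms are orthogonal.
Hence $\|W_{j+1}\|\ge\frac12\epsilon_j\|W_j\|^2$. Since
$\|W_1\|=e^{2a}$, it follows that $\log\|W_j\|\ge(a-b)2^j$ for all
$j\ge1$.

The norm of $p(t)^{\pm1}$ is $e^{2a}$ for odd $t$ and $1$ for even $t$.
If $2^{j-1}\le t<2^j$, then $\|W_j\|\le e^{a(2^j-t)}\|W(t)\|$.
Therefore
\begin{equation}\label{eq:W}
  e^{(a-2b)t}\le\|W(t)\|\le e^{a(t+1)},\qquad t\ge1 .
\end{equation}

Now $\Pi=\exp\xi$, where $\xi=\sum_j\epsilon_j\sigma_jH_j$. By
Lemma~\ref{lem:towers} a) and \eqref{eq:concave}, $\xi$ has modulus
$C\omega$. In discrete time take the generator $\exp\xi$ on $U$. In
continuous time take the generator $t_0^{-1}w(u)\xi(x)$ at $f^{ut_0}x$,
$0\le u\le1$. Let it be trivial elsewhere. The periodic orbit
obstruction vanishes by Lemma~\ref{lem:towers} c), and the cocycle is
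unbounded along the orbit of $x_0$ by \eqref{eq:W}. This proves the
statement about $SL(2,\R)$.

\subsubsection{A contracted vector}

Let $v_t$ be a unit vector with $\|W(t)v_t\|=\|W(t)\|^{-1}$. Then
\[
  |\sin\angle(v_t,v_{t+1})|\,\|W(t)\|\le\|W(t)v_{t+1}\|
  \le e^{2a}\|W(t+1)\|^{-1}.
\]
By \eqref{eq:W}, the lines $\R v_t$ converge to a line $\R v$,
$\|v\|=1$, and $|\sin\angle(v_t,v)|\le Ce^{-2(a-2b)t}$. Consequently
\begin{equation}\label{eq:contract}
  \|W(t)v\|\le e^{-(a-2b)t}+Ce^{at}e^{-2(a-2b)t}\le Ce^{-12\kappa t}.
\end{equation}

\subsubsection{The nonlinear cocycle}

Let $s=\sum_jc_j\sigma_j$. The Lipschitz constant of the $j$-th term is
at most $4\rho_j$, so $s$ is Lipschitz. Let $\Phi$ be given by
Lemma~\ref{lem:realize}, with $s'=0$. Its periodic orbit obstruction
vanishes by Lemma~\ref{lem:towers} c), applied to $P_j(u)=P(c_ju)$.

At the return $g^tx_0$, where $t=2^j(2k+1)$, the cocycle applies the map
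$P((-1)^kc_j)$. By \eqref{eq:linear} this map agrees with the linear map
$p(t)$, extended by the identity in the other coordinates, on the ball
of radius $\vartheta r_j$. Since $t\ge2^j$, \eqref{eq:contract} gives
$\|W(t-1)v\|\le C'r_j$, with $C'$ independent of $t$. Take $y=0$ and
$y'=(\vartheta/C')v$. By induction on $t$, after the passage through
$g^tx_0$ the images of $y$ and $y'$ are $0$ and $W(t)y'$. Their distance
tends to $0$ by \eqref{eq:contract}. As the return times are bounded,
(2) follows.

If $\phi:M\to\homeo(N)$ were a continuous solution, the distance in (2)
would be at least
$\min_{x}d\bigl(\phi(x)\phi(x_0)^{-1}y,\phi(x)\phi(x_0)^{-1}y'\bigr)$,
which is positive by compactness. \qed

\subsection{Proof of Theorem~\ref{thm:dini}}

In Section~\ref{sec:comm} take $r_k=L^{-10(k+1)}$ and $H_k=\Id$. Since
\eqref{D} fails, $\sum_k\epsilon_k=\infty$. Let $q\in\HH$ be a fixed
point of $g$, and for $x\in\Sigma\setminus\{q\}$ put
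\[
  m(x)=\frac1{10\log L}\,\log^+\frac{\rho_*}{L\,d(x,q)} .
\]
Then $|m(gx)-m(x)|\le0.1$ on $U\setminus\{q\}$, and $m$ vanishes outside
$U\cap g(U)$. Choose Lipschitz functions
$\gamma_0,\gamma_1:\R\to[0,1]$ such that $\gamma_0$ is $0$ on
$(-\infty,0]$ and $1$ on $[0.5,\infty)$, while $\gamma_1$ is $1$ on
$[-0.1,0.6]$ and $0$ outside $(-0.2,0.7)$. For $x\ne q$ define
\begin{gather*}
  u_k(x)=c_k\,\gamma_0(m(x)-k),\qquad
  \psi(x)=\cdots\circ P(u_2(x))\circ P(u_1(x)),\\
  s^-(x)=\sum_{k\ge1}\gamma_1(m(x)-k)\,u_k(x),\qquad
  s^+(x)=\sum_{k\ge1}\gamma_1(m(x)-k)\,u_k(gx),
\end{gather*}
and let $s^\pm(q)=0$. The composition is finite, and each sum has at
most one nonzero term. Where the $k$-th term is not zero, $d(x,q)$ is
comparable to $r_k$, and $m$ and $m\circ g$ have local Lipschitz
constant $C/r_k$. Since $c_k=4r_k$, the functions $s^\pm$ are Lipschitz.
They have compact support in $U$.

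We claim that for $x\in U\setminus\{q\}$
\begin{equation}\label{eq:psi}
  P(s^+(x))\circ P(-s^-(x))=\psi(gx)\circ\psi(x)^{-1}.
\end{equation}
If $m(x)-k\in[-0.1,0.6]$ for some $k\ge1$, then at both $x$ and $gx$ we
have $u_i=c_i$ for $i<k$ and $u_i=0$ for $i>k$. So both sides equal
$P(u_k(gx))\circ P(-u_k(x))$. Otherwise $u_k(x)=u_k(gx)$ for all $k$,
and both sides are the identity.

Let $\Phi$ be given by Lemma~\ref{lem:realize}, with $s=-s^-$ and
$s'=s^+$. It is trivial over the period of $q$. Along any other periodic
orbit the product of the maps \eqref{eq:psi} telescopes to the identity.
Indeed, let $x'$ be the first return of $x$ to $U$. Either $x'=gx$, or
else $gx\notin U$ and $x'\notin g(U)$, and then
$\psi(gx)=\psi(x')=\Id$.

Finally take $x\in\HH\setminus\{q\}$ with $g^nx\to q$. The cocycle from
$x$ to $g^nx$ is $\psi(g^nx)\circ\psi(x)^{-1}$. The numbers $m(g^nx)$
tend to infinity by steps of at most $0.1$. So for every large $k$ one
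of them lies in $[k+0.5,k+1]$, and then
$\psi(g^nx)=P(c_k)\circ\cdots\circ P(c_1)$. By \eqref{eq:linear}, the
derivative of this map at $0$ is
$e^{\epsilon_1+\dots+\epsilon_k}\Id$, which is unbounded. A continuous
solution in $\diff^1(N)$ would make $D\Phi$ bounded. \qed

\begin{thebibliography}{dlLW11}

\bibitem[AK70]{AK70} D.~V. Anosov and A.~B. Katok. New examples in
  smooth ergodic theory. Ergodic diffeomorphisms. \emph{Trans. Moscow
    Math. Soc.}, 23:1--35, 1970.

\bibitem[AKL18]{AKL18} A.~Avila, A.~Kocsard, and X.-C. Liu. Liv\v{s}ic
  theorem for diffeomorphism cocycles. \emph{Geom. Funct. Anal.},
  28:943--964, 2018.

\bibitem[BCS13]{BCS13} C.~Bonatti, S.~Crovisier, and K.~Shinohara. The
  $C^{1+\alpha}$ hypothesis in Pesin theory revisited. \emph{J. Mod.
    Dyn.}, 7:605--618, 2013.

\bibitem[BLR26]{BLR26} L.~Backes, B.~Rilho Lemos, and B.~Rocha. Periodic
  approximation of Lyapunov exponents for cocycles admitting invariant
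  holonomies. arXiv:2608.23481, 2026.

\bibitem[Boc25]{Boc25} J.~Bochi. An isolated Lyapunov exponent.
  arXiv:2503.23054, 2025.

\bibitem[dlLW10]{dlLW10} R.~de~la Llave and A.~Windsor. Liv\v{s}ic
  theorems for non-commutative groups including diffeomorphism groups
  and results on the existence of conformal structures for Anosov
  systems. \emph{Ergodic Theory Dynam. Systems}, 30:1055--1100, 2010.
  arXiv:0711.3229.

\bibitem[dlLW11]{dlLW11} R.~de~la Llave and A.~Windsor. Smooth
  dependence on parameters of solutions to cohomology equations over
  Anosov systems with applications to cohomology equations on
  diffeomorphism groups. \emph{Discrete Contin. Dyn. Syst.},
  29:1141--1154, 2011.

\bibitem[FH19]{FH19} T.~Fisher and B.~Hasselblatt. \emph{Hyperbolic
    Flows}. European Mathematical Society, 2019.

\bibitem[GG17]{GG17} G.~Grabarnik and M.~Guysinsky. Liv\v{s}ic theorem
  for Banach rings. \emph{Discrete Contin. Dyn. Syst.}, 37:4379--4390,
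  2017.

\bibitem[JZ26]{JZ26} O.~Jenkinson and H.~Zhao. Sharpness of the Dini
  condition in Liv\v{s}ic's theorem and the Ma\~n\'e lemma.
  arXiv:2611.38520, 2026.

\bibitem[JZZ26]{JZZ26} O.~Jenkinson, Y.~Zhang, and H.~Zhao. The
  convergence-divergence criterion for the Ma\~n\'e cohomology lemma and
  Liv\v{s}ic theorem. arXiv:2610.32484, 2026.

\bibitem[Kal11]{Kal11} B.~Kalinin. Liv\v{s}ic theorem for matrix
  cocycles. \emph{Ann. of Math. (2)}, 173:1025--1042, 2011.

\bibitem[KH95]{KH95} A.~Katok and B.~Hasselblatt. \emph{Introduction to
    the Modern Theory of Dynamical Systems}. Cambridge University Press,
  1995.

\bibitem[KP16]{KP16} A.~Kocsard and R.~Potrie. Liv\v{s}ic theorem for
  low-dimensional diffeomorphism cocycles. \emph{Comment. Math. Helv.},
  91:39--64, 2016. Statements are quoted from arXiv:1409.4138.

\bibitem[Liv71]{Liv71} A.~N. Liv\v{s}ic. Certain properties of the
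  homology of $Y$-systems. \emph{Mat. Zametki}, 10:555--564, 1971.

\bibitem[Liv72]{Liv72} A.~N. Liv\v{s}ic. Cohomology of dynamical
  systems. \emph{Izv. Akad. Nauk SSSR Ser. Mat.}, 36:1296--1320, 1972.

\bibitem[NT95]{NT95} V.~Ni\c{t}ic\u{a} and A.~T\"or\"ok. Cohomology of
  dynamical systems and rigidity of partially hyperbolic actions of
  higher-rank lattices. \emph{Duke Math. J.}, 79:751--810, 1995.

\bibitem[Pug84]{Pug84} C.~Pugh. The $C^{1+\alpha}$ hypothesis in Pesin
  theory. \emph{Publ. Math. Inst. Hautes \'Etudes Sci.}, 59:143--161,
  1984.

\bibitem[Sad26]{Sad26} V.~Sadovskaya. Periodic data conjugacy for
  diffeomorphism cocycles. arXiv:2610.35460, 2026.

\bibitem[Sch98]{Sch98} S.~J. Schreiber. On growth rates of subadditive
  functions for semiflows. \emph{J. Differential Equations},
  148:334--350, 1998.

\bibitem[You97]{You97} L.-S. Young. Lyapunov exponents for some
  quasi-periodic cocycles. \emph{Ergodic Theory Dynam. Systems},
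  17:483--504, 1997.

\end{thebibliography}

\end{document}
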